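\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\SYM}{\textbf{SYM}}
\newcommand{\CVX}{\textbf{CVX}}
\newcommand{\SEP}{\textbf{SEP}}
\newcommand{\E}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\T}{\mathbf T}
\newcommand{\vm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\dc}{d_{\mathrm{cond}}}
\newcommand{\dKS}{d_{\mathrm{KS}}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\Lip}{\mathrm{Lip}}
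\newcommand{\eps}{\varepsilon}
\newcommand{\bck}[1]{\langle #1\rangle}

\begin{document}
\title{The one-step replica symmetry breaking phase of random constraint satisfaction problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts that beyond the condensation threshold a random constraint satisfaction problem typically exhibits exactly one step of replica symmetry breaking (`1RSB') [Krzakala et al., PNAS 2007]. We prove this prediction at positive temperature for almost every model in a broad class, without assuming that the arity, the degree or the domain is large. Almost every model that condenses before the Kesten--Stigum bound has an interval of densities on which the M\'ezard--Parisi hierarchy terminates after one step and the 1RSB formula for the free energy is exact. The transition is of second order. After a vanishing perturbation the overlap takes two values and the states have Poisson--Dirichlet weights. These results follow from a criterion that involves replica symmetric quantities only, which we also verify for the diluted $k$-spin model for all even $k\geq6$ and all temperatures.
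\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
In a random constraint satisfaction problem (`CSP') constraints are scattered over $n$ variables so that a typical variable takes part in a bounded number $d$ of them. Krzakala, Montanari, Ricci-Tersenghi, Semerjian and Zdeborov\'a~\cite{pnas} proposed a phase diagram common to many such problems. Its centrepiece is the condensation threshold $\dc$. Below $\dc$ the free energy matches its first moment bound and two random solutions look independent. Beyond $\dc$ the diagram predicts \emph{one-step replica symmetry breaking}. A few states with Poisson--Dirichlet weights should carry the Boltzmann distribution, the overlap should take two values, and the free energy should be given by the 1RSB formula of M\'ezard and Parisi~\cite{MP}.

The first half of this picture has been proved for a broad class of models~\cite{SoftCon,CKM,CKPZ}. Coja-Oghlan, Kapetanopoulos and M\"uller~\cite{CKM} singled out the regime $d>\dc$ as an open problem. At positive temperature the free energy is now known to be an infimum over hierarchies with arbitrarily many steps of symmetry breaking~\cite{OAI,Pan1,Pan2}. This leaves open how many steps actually occur. That one step suffices was proved for regular $k$-NAESAT with very large $k$~\cite{NSS,SSZ}, by an argument that relies on clusters being almost entirely frozen.

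In this paper we show that one step is the rule. Our argument needs no frozen variables and no large parameter. We begin with some examples.

\subsection{The diluted $k$-spin model}
This is random $k$-XORSAT at positive temperature, a standard test case of the cavity method~\cite{FLRZ}. Choose $\Po(dn/k)$ uniformly random $k$-tuples of variables, give each tuple $a$ a uniform sign $J_a$, and let
$$Z=\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\beta\sum_aJ_a\prod_{x\in a}\sigma_x\Big).$$
Let $\dc$ be the largest $d$ for which $\frac1n\E\ln Z\to\ln2+\frac dk\ln\cosh\beta$. Given a distribution $\mu$ on the probability measures on $[-1,1]$, draw $S_{a,j}$ from $\mu$ and then $\theta_{a,j}$ from $S_{a,j}$, all independently. Put $x_a=J_a\tanh(\beta)\prod_{j<k}\theta_{a,j}$, and let $\E'$ average over the $\theta_{a,j}$ only.

\begin{theorem}\label{Thm_spin}
For every even $k\geq6$ and every $\beta>0$ there is $\eps>0$ such that for $\dc<d<\dc+\eps$,
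\begin{multline*}
\lim_{n\to\infty}\frac1n\E\ln Z=\frac dk\ln\cosh\beta\\
+\min_{0<m<1,\ \mu}\ \frac1m\E\bigg[\ln\E'\Big(\sum_{s=\pm1}\prod_{a=1}^{\Po(d)}(1+sx_a)\Big)^m-\frac{d(k-1)}k\ln\E'(1+x_1\theta_{1,k})^m\bigg].
\end{multline*}
Indeed, the model has a 1RSB transition in the sense of Definition~\ref{Def_1rsb}.
\end{theorem}

\subsection{Graph colouring and $k$-NAESAT}
At inverse temperature $\beta$ each monochromatic edge, respectively each violated clause, incurs a penalty factor $e^{-\beta}$. For colouring this gives the Potts antiferromagnet. We add $\Po(b_1dn)$ weak binary and $\Po(b_2dn)$ weak quaternary parity-type constraints, defined in Section~\ref{Sec_phase}.

\begin{theorem}\label{Thm_col}
Consider $q$-colouring with $q\geq11$ and any $\beta>0$, or $q$-colouring with $q\geq5$ and large $\beta$, or $k$-NAESAT with $k\geq5$ and large $\beta$. For Lebesgue almost all sufficiently small $b_1,b_2>0$ the resulting model has a 1RSB transition.
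\end{theorem}

\section{Main results}

\subsection{Random constraint satisfaction problems}
Let $\Omega$ be a set of size $q\geq2$ and let $u$ be the uniform distribution on $\Omega$. Write $\cP(\mathcal X)$ for the probability measures on a compact space $\mathcal X$, with the weak topology. We view $\cP(\Omega)$ as a Euclidean simplex with vertices $s\in\Omega$.

A \emph{weight function} is a map $\psi:\Omega^k\to(0,\infty)$ of some arity $k=k_\psi\geq2$. We extend it multilinearly to $(\RR^\Omega)^k$. A \emph{model} is a finitely supported measure $\nu$ on weight functions that is invariant under permutations of the arguments. We write $\nu[\,\cdot\,]$ for the integral over $\psi$. The random CSP with model $\nu$ has $n$ variables and, for each $\psi$, $\Po(\nu(\psi)n)$ constraints $a$ with $\psi_a=\psi$. These are attached to independent uniform tuples $\partial a$ of variables. The partition function is $Z=\sum_{\sigma\in\Omega^n}\prod_a\psi_a(\sigma_{\partial a})$, and the Boltzmann distribution is proportional to the summand. We use three assumptions.
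\begin{description}
\item[SYM] For all $\psi$ in the support of $\nu$ and all $s\in\Omega$ we have $\psi(s,u,\ldots,u)=1$.
\item[CVX] There is $\kappa>\max_{\psi,\sigma}\psi(\sigma)$ such that for all $j\geq1$ the function
$$\phi_j:\rho\in\cP(\Omega^j)\mapsto\nu\Big[\E\prod_{i=1}^j\big(\kappa-\psi(\sigma_{1,i},\ldots,\sigma_{k,i})\big)\Big]$$
is convex, where $\sigma_1,\ldots,\sigma_k$ are independent samples from $\rho$.
\item[SEP] For every $\eta\in\cP(\Omega)\setminus\{u\}$ some $\psi$ in the support of $\nu$ has $\psi(\eta,\ldots,\eta)\neq1$.
\end{description}
Condition \SYM\ is that of~\cite{CKM}, rescaled. Condition \CVX\ is the usual type of hypothesis for the interpolation method~\cite{COP,FL,PT}. It persists when $\kappa$ is increased, as one sees by expanding the product. Hence it is preserved under sums of models. We indicate in brackets which assumptions a statement needs.

Under \SYM\ and \CVX\ the free energy $F(\nu)=\lim\frac1n\E\ln Z$ exists and is at most $\ln q$ (Proposition~\ref{Prop_MP}). We study the models $d\nu$, $d>0$, and put
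$$\dc=\dc(\nu)=\sup\{d:F(d\nu)=\ln q\}.$$
Let $\Phi_\psi$ be the doubly stochastic matrix with entries $\psi(s,t,u,\ldots,u)/q$. The \emph{Kesten--Stigum bound} $\dKS\in(0,\infty]$ is the reciprocal of the norm of the symmetric operator $\Xi=\nu[k(k-1)\Phi_\psi\otimes\Phi_\psi]$ on $\one^\perp\otimes\one^\perp$. We are concerned with the case $\dc<\dKS$, in which the transition is predicted to be discontinuous.

\subsection{The M\'ezard--Parisi hierarchy}
Let $\T_\ell=\T_\ell(\nu)$ be the following random tree. The root is a variable of generation $0$. Each variable of generation less than $\ell$ has $\Po(k\nu(\psi))$ child constraints with weight function $\psi$, and each of these has $k-1$ child variables. The \emph{leaves} are the variables of generation $\ell$; they form the set $L$. For \emph{inputs} $\eta=(\eta^v)_{v\in L}\in\cP(\Omega)^L$ let
$$z(\eta)=\sum_\sigma\prod_{x\notin L}\frac1q\prod_{v\in L}\eta^v(\sigma_v)\prod_a\psi_a(\sigma_{\partial a}).$$
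Let $f(\eta)\in\cP(\Omega)$ be the root marginal of the distribution proportional to the summand.

Put $\mathcal X_0=\cP(\Omega)$ and $\mathcal X_{l+1}=\cP(\mathcal X_l)$. A \emph{trial} of depth $r\geq0$ consists of $\mu\in\mathcal X_{r+1}$ and a vector $\vm$ with $0=m_0\le m_1\leq\cdots\leq m_r\leq m_{r+1}=1$. It is \emph{proper} if these inequalities are strict. A trial generates a \emph{chain}: draw $X_0$ from $\mu$ and then $X_l$ from $X_{l-1}$, ending with $X_r\in\cP(\Omega)$. We write
$$\eta_l=\E[X_r\mid X_l],\qquad\pi_l=\text{law of }\eta_l,\qquad R(\pi)=\int|\eta-u|^2\,\mathrm d\pi(\eta),\qquad R_l=R(\pi_l),\qquad p_l=m_{l+1}-m_l.$$
Attach independent chains to the leaves, or to the arguments of a weight function. Let $\cF_l$ be generated by the tree and the chains up to level $l$, and let $\E_l=\E[\,\cdot\mid\cF_l]$. For a positive function $g$ of the endpoints of the chains define $g_r=g$ and $g_{l-1}=(\E_{l-1}g_l^{m_l})^{1/m_l}$, read as a geometric mean if $m_l=0$. With $z$ evaluated on $\T_1$, set
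$$\cB_\nu(\vm,\mu)=\ln q+\E\ln z_0-\nu[(k-1)\E\ln\psi_0].$$
Let $F_r(\nu)$ be the minimum of this continuous functional over the compact set of trials of depth $r$. Thus $F_0$ is the replica symmetric formula, $F_1$ is the 1RSB formula, and $F_0\geq F_1\geq\cdots$. The \emph{trivial} trial has $r=0$ and $\mu=\delta_u$. Its value is $\ln q$.

\subsection{The 1RSB phase}\label{Sec_phase}
The \emph{overlap} of $\sigma,\tau\in\Omega^n$ is $\rho(\sigma,\tau)=\frac1n|\{x:\sigma_x=\tau_x\}|-\frac1q$.

\begin{definition}\label{Def_1rsb}
A model $\nu$ has a \emph{1RSB transition} if there is $\eps>0$ such that for each $d\in(\dc,\dc+\eps)$ there is a proper trial $(m_d,\mu_d)$ of depth one with the following properties.
\begin{enumerate}
\item[(i)] $F(d\nu)=F_1(d\nu)=\cB_{d\nu}(m_d,\mu_d)<F_0(d\nu)=\ln q$.
\item[(ii)] As $d\downarrow\dc$ we have $\ln q-F(d\nu)\asymp(d-\dc)^2$ and $1-m_d\asymp d-\dc$. Moreover $R_0\to0$, while $R_1$ stays bounded away from $0$.
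\item[(iii)] There is a random perturbation of the Boltzmann weights that changes $\E\ln Z$ by $o(n)$, after which the overlaps $(\rho(\sigma_i,\sigma_j))_{i<j}$ of independent Boltzmann samples converge in law to $(R_{\one\{\alpha_i=\alpha_j\}})_{i<j}$. Here the $\alpha_i$ are independent samples from a Poisson--Dirichlet probability vector with parameter $m_d$.
\end{enumerate}
\end{definition}

Let $h_1,h_2,\ldots$ be drawn independently and uniformly from the functions $\pm\frac12(\one\{\,\cdot=s\}-1/q)$, $s\in\Omega$. For even $K$ and $0<a\leq1$ let $\nu_{K,a}$ be the law of the weight function $1+a\prod_{i=1}^Kh_i(\sigma_i)$, and let $\nu_K=\nu_{K,1}$. For $q=2$ these are $K$-spin models. The following theorem is our main result.

\begin{theorem}[\SYM, \CVX]\label{Thm_main}
For every model $\nu$ and Lebesgue almost every $b\in(0,\infty)^2$ the following holds for $\nu^b=\nu+b_1\nu_2+b_2\nu_4$. If $\dc(\nu^b)<\dKS(\nu^b)$, then $\nu^b$ has a 1RSB transition.
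\end{theorem}

\subsection{A criterion}
Let $\Lambda(x)=x\ln x$ and let $\cP_*^2$ be the set of all $\pi\in\cP(\cP(\Omega))$ with mean $u$. Draw the inputs on $\T_1$ independently from $\pi\in\cP_*^2$. Then $\E z=1$, and we let $\cT\pi\in\cP_*^2$ be the law of $f$ after reweighting by $z$. Further, let
$$\Delta(\nu,\pi)=\E\Lambda(z)-\nu[(k-1)\E\Lambda(\psi(\eta^1,\ldots,\eta^k))].$$
Then $\ln q+\Delta$ is the Bethe functional of~\cite{CKM}. For the critical model $\dc\nu$ define
$$\cC=\{\pi\in\cP_*^2\setminus\{\delta_u\}:\ \cT\pi=\pi,\ \Delta(\dc\nu,\pi)=0\}.$$
Let $\eta^{v\to s}$ be $\eta$ with the input at $v$ replaced by $s$. On $\T_\ell(\dc\nu)$, with independent inputs from $\pi$, put
$$\osc_v=\max_{s,t\in\Omega}|f(\eta^{v\to s})-f(\eta^{v\to t})|,\qquad\chi_\ell(\pi)=\E\sum_{v\in L}z(\eta)\,\osc_v^2.$$
We call $\pi$ \emph{stable} if its susceptibility $\sum_\ell\chi_\ell(\pi)$ is finite. For a signed measure $\delta$ on $\cP(\Omega)$ write $\delta\succeq0$ if $\int g\,\mathrm d\delta\geq0$ for all continuous convex $g$. Write $\pi\preceq\pi'$ if $\pi'-\pi\succeq0$.

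\begin{theorem}[\SYM, \CVX, \SEP]\label{Thm_crit}
Suppose that $\dc<\dKS$, that every $\pi\in\cC$ is stable, and that no two distinct elements of $\cC$ are comparable under $\preceq$. Then $\nu$ has a 1RSB transition.
\end{theorem}

\subsection{Discussion and related work}
The closest earlier results are those of Sly, Sun and Zhang~\cite{SSZ} and of Nam, Sly and Sohn~\cite{NSS} on regular $k$-NAESAT for large $k$. For the fully connected pure $p$-spin model, whose order parameter is a measure on an interval, Zhou~\cite{Zhou} established a 1RSB phase for all $p\geq3$. The 1RSB value of the $k$-SAT \emph{satisfiability} threshold is due to Ding, Sly and Sun~\cite{DSS} for large $k$ and to Achlioptas and Vorobyev~\cite{AV} for all $k\geq3$.

Our main external input is Panchenko's lower bound on the free energy~\cite{Pan2}. Two ideas come from physics. M\'ezard and Montanari~\cite{MM} observed that at $m=1$ the 1RSB equations reduce to the map $\cT$. Montanari and Ricci-Tersenghi~\cite{MRT} identified two ways in which a 1RSB solution can fail: states may split, or they may aggregate. Propositions~\ref{Prop_top} and~\ref{Prop_bottom} rule out these two possibilities for global minimisers, uniformly in the depth.

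The results have limitations. Unlike~\cite{CKM} we do not treat hard constraints, because our estimates depend on $\min\psi$. The number $\eps$ is not explicit. We do not verify the criterion for the unperturbed Potts or NAESAT models. The criterion can also fail: for a product of two models that have 1RSB transitions at the same density, $\cC$ contains comparable elements.

\section{Examples}\label{Sec_ex}
Normalise the $k$-spin, colouring and NAESAT models to have total mass $1/k$ and weight functions of mean one. Conditions \SYM\ and \SEP\ are immediate for these models and for $\nu_{K,a}$.

We turn to \CVX. For $\nu_{K,a}$ and the even $k$-spin model, $\phi_j$ is a non-negative combination of even powers of linear forms in $\rho$, since the odd terms of the expansion cancel by sign symmetry. For the other two models we may check convexity with $\kappa=\max\psi$. For colouring $\phi_j$ is then a positive multiple of $|\rho|^2$. For NAESAT it is a positive multiple of $\sum_{\tau\in\{\pm1\}^j}(\rho(\tau)+\rho(-\tau))^k$.

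The $k$-spin model has $\dKS=\infty$ for $k\geq3$. Hence Theorem~\ref{Thm_spin} follows from Theorem~\ref{Thm_crit} and the next lemma, which we prove in Appendix~\ref{Apx}.

\begin{lemma}\label{Lem_spin}
In the $k$-spin model with even $k\geq6$ the elements of $\cC$ are stable and pairwise incomparable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Thm_col}]
Lemma~\ref{Lem_dc} below gives $\dc\leq\ln q/\nu[\E\Lambda(\psi(\sigma))]$, with $\sigma$ uniform. This bound and $\dKS$ are continuous in $b$. By Theorem~\ref{Thm_main} it suffices to show that the bound is less than $\dKS$ at $b=0$.

For colouring write $\psi=1-\lambda(q\one\{s=t\}-1)$, so that $\dKS=\lambda^{-2}$. All moments of $q\one\{s=t\}-1$ are non-negative, whence $\E\Lambda(\psi)\geq(q-1)\lambda^2/2$. So it suffices that $4\ln q<q-1$, which holds for $q\geq11$. As $\beta\to\infty$ the required inequality becomes $2\ln q/\ln\frac q{q-1}<(q-1)^2$, which holds for $q\geq5$. For NAESAT the limiting inequality follows from $k2^{k-1}\ln2<(2^{k-1}-1)^2/(k-1)$, which holds for $k\geq5$.
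\end{proof}

\section{Preliminaries and notation}

\subsection{Basics}
From now on all models satisfy \SYM\ and \CVX. Constants $C,c>0$ may change from line to line. They never depend on the trial or its depth. They do not depend on $\ell$ or on the tree unless this is indicated.

Let $\gamma$ be an upper bound on $\ln(\psi(\sigma)/\psi(\tau))$. By \SYM\ we have $z=1$ and $f=u$ if all inputs equal $u$. Both $z$ and $zf$ are affine in each input, and changing one input changes $\ln z$ by at most $\gamma$. Moreover,
\begin{equation}\label{eq_mix}
f(\eta)=\sum_{s\in\Omega}a_sf(\eta^{v\to s}),\qquad a_s=\eta^v(s)z(\eta^{v\to s})/z(\eta).
\end{equation}
The $a_s$ are $C$-Lipschitz in $\eta^v$. Thus $f$ is $C\osc_v$-Lipschitz in $\eta^v$.

For an ancestor $w$ of $v$ let $M_{w,v}$ be the product of the matrices $\Phi$ along the path from $w$ to $v$, each taken for the two positions that the path uses. Let $\|M_{w,v}\|$ be its norm on $\one^\perp$. Bounding this by the Frobenius norm gives, on $\T_\ell(\dc\nu)$,
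\begin{equation}\label{eq_KS}
\tfrac12\chi_\ell(\delta_u)\leq\E\sum_{v\in L}\|M_{\mathrm{root},v}\|^2\leq q(\dc/\dKS)^\ell.
\end{equation}
Finally, \SYM\ and the case $j=1$ of \CVX\ show that
\begin{equation}\label{eq_bal}
\eta\mapsto\nu[\psi(\eta,\ldots,\eta)]\quad\text{is concave on $\cP(\Omega)$ and maximal at $u$.}
\end{equation}

\subsection{Cascades}
Given a proper trial, let $(w_\alpha)_{\alpha\in\mathbb N^r}$ be the Ruelle probability cascade with parameters $\vm$. Let each chain branch into infinitely many independent continuations at every level. This gives an array of endpoints $(\eta_\alpha)_{\alpha\in\mathbb N^r}$. With $\bck g=\sum_\alpha w_\alpha g(\eta_\alpha)$ we have $\E\ln g_0=\E\ln\bck g$. Two samples from $w$ share exactly $l$ initial coordinates with probability $p_l$; see~\cite[Chapter~2]{book}.

Let $\cE_\psi(\mu_1,\ldots,\mu_k)=\E\ln\psi_0$, where the $i$th chain is started from $\mu_i$. This expression is multilinear, and we abbreviate $\cE_\psi(\mu)=\cE_\psi(\mu,\ldots,\mu)$. For $\boldsymbol\alpha=(\alpha_1,\ldots,\alpha_j)$ let $\rho^\mu_{\boldsymbol\alpha}=\E[\eta_{\alpha_1}\otimes\cdots\otimes\eta_{\alpha_j}]$, which is linear in $\mu$. Expanding the logarithm around $\kappa$ yields
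\begin{equation}\label{eq_series}
\nu[\cE_\psi(\mu)]=\nu[\ln\kappa]-\sum_{j\geq1}\frac1{j\kappa^j}\sum_{\boldsymbol\alpha}\E[w_{\alpha_1}\cdots w_{\alpha_j}]\,\phi_j(\rho^\mu_{\boldsymbol\alpha}).
\end{equation}

\begin{proposition}[\SYM, \CVX]\label{Prop_MP}
The limit $F(\nu)$ exists and equals $\inf_rF_r(\nu)$.
\end{proposition}
\begin{proof}
Panchenko~\cite[Theorem~2.3]{Pan2} proved that for every model, with no symmetry or convexity assumption, $\liminf\frac1n\E\ln Z$ is at least the infimum of $\cB_\nu$ over the proper trials with deterministic $X_0$.

The upper bound is the interpolation of~\cite{FL,PT}, which we recall. By continuity it suffices to treat a proper trial. For $t\in[0,1]$ take the CSP with model $t\nu$. For each $\psi$ add $\Po((1-t)k\nu(\psi))$ factors $\psi(\sigma_x,\eta_\alpha^2,\ldots,\eta^k_\alpha)$ at each variable $x$, and $\Po(t(k-1)\nu(\psi)n)$ factors $\psi(\eta_\alpha^1,\ldots,\eta_\alpha^k)$, all with fresh arrays. Sum over $(\sigma,\alpha)$ with weights $w_\alpha$. The free energy of this system is $\ln q+\E\ln z_0$ at $t=0$, and $\frac1n\E\ln Z+\nu[(k-1)\cE_\psi(\mu)]$ at $t=1$. Expanding as in \eqref{eq_series}, we find that its derivative is
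$$-\sum_{j\geq1}\frac1{j\kappa^j}\E\big[\phi_j(\rho')-\phi_j(\rho^\mu_{\boldsymbol\alpha})-\nabla\phi_j(\rho^\mu_{\boldsymbol\alpha})\cdot(\rho'-\rho^\mu_{\boldsymbol\alpha})\big]\leq0.$$
Here $(\sigma_i,\alpha_i)_{i\leq j}$ are samples from the interpolating system, and $\rho'$ is the joint empirical distribution of $\sigma_1,\ldots,\sigma_j$.
\end{proof}

\subsection{The cavity equation}
On $\T_\ell$ define the mean one martingale
\begin{equation}\label{eq_W}
W_l=\prod_{j=1}^l(z_j/z_{j-1})^{m_j}=z_l^{m_{l+1}}\exp\Big(-\sum_{j=0}^lp_j\ln z_j\Big).
\end{equation}
The second form follows by summation by parts. Define $W_l^\psi$ likewise, with $\psi$ in place of $z$. Under the measure reweighted by $W_r$ put $Y_r=f$, and let $Y_{l-1}$ be the conditional law of $Y_l$ given $\cF_{l-1}$. Then $(Y_l)$ is a chain.

Let $g$ be a positive function of $Y_r$ and of the endpoints of further independent chains. Downward induction on $l$ shows that
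\begin{equation}\label{eq_chain}
(zg)_l=z_l\,g_l,\qquad\text{where $g_l$ is computed from the chain $Y$ and the further chains.}
\end{equation}
Let $\hat\mu$ be the law of $Y_0$ on $\T_1$. The trial solves the \emph{cavity equation} if $\hat\mu=\mu$. In that case $Y_0$ has law $\mu$ on every $\T_\ell$, by \eqref{eq_chain} applied to the subtrees below the root.

The constraints of $\T_1$ and their chains form a Poisson process. By \eqref{eq_chain}, inserting one constraint with chains started from $\mu_2,\ldots,\mu_k$ increases $\E\ln z_0$ by $\cE_\psi(\hat\mu,\mu_2,\ldots,\mu_k)$. Suppose that the intensities or weight functions of $\nu_t$ vary smoothly and that $\mu_t$ moves along a segment. Then
\begin{equation}\label{eq_dB}
\frac{\mathrm d}{\mathrm dt}\cB_{\nu_t}(\vm,\mu_t)=\frac{\mathrm d}{\mathrm dt}\nu_t\big[k\,\cE_\psi(\hat\mu,\mu_t,\ldots,\mu_t)-(k-1)\cE_\psi(\mu_t)\big],
\end{equation}
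where $\hat\mu$ is held fixed on the right. For fixed $\mu$ the second derivative of $\cB_{\nu_t}$ is bounded uniformly in the trial. This follows from the cascade representation, because each constraint contributes a bounded smooth term to the logarithm of each summand.

\subsection{The Bethe functional}
Put $\cJ_\psi(\pi_1,\ldots,\pi_k)=\int\Lambda(\psi)\,\mathrm d\pi_1\cdots\mathrm d\pi_k$ and $J_\nu(\pi)=\nu[\cJ_\psi(\pi,\ldots,\pi)]$. Under \SEP, Jensen's inequality gives $J_\nu(\pi)>0$ for all $\pi\in\cP_*^2\setminus\{\delta_u\}$.

Both $\Delta$ and $\cT$ are everywhere convergent power series in the intensities and in $\pi$, with respect to the total variation norm. Inserting into $\T_1$ a constraint with inputs from $\pi_2,\ldots,\pi_k\in\cP_*^2$ multiplies $z$ by $\psi(f,\eta^2,\ldots,\eta^k)$, which has conditional mean one. So it increases $\E\Lambda(z)$ by $\cJ_\psi(\cT\pi,\pi_2,\ldots,\pi_k)$. Hence, for $\delta$ of zero mass and zero mean,
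\begin{equation}\label{eq_dDelta}
\begin{split}
D\Delta[\dot\nu,\delta]={}&\dot\nu\big[k\cJ_\psi(\cT\pi,\pi,\ldots,\pi)-(k-1)\cJ_\psi(\pi,\ldots,\pi)\big]\\
&+\nu\big[k(k-1)\cJ_\psi(\cT\pi-\pi,\delta,\pi,\ldots,\pi)\big].
\end{split}
\end{equation}
At a fixed point of $\cT$ this equals $J_{\dot\nu}(\pi)$. Moreover, Taylor expansion at $m=1$ gives
\begin{equation}\label{eq_m1}
F(\nu)\leq\cB_\nu(m,\delta_\pi)=\ln q-(1-m)\Delta(\nu,\pi)+O((1-m)^2).
\end{equation}

\begin{lemma}[\SYM, \CVX, \SEP]\label{Lem_dc}
We have $0<\dc\leq\ln q/\nu[\E\Lambda(\psi(\sigma))]<\infty$, with $\sigma$ uniform. For $d\leq\dc$ we have $F(d\nu)=\ln q$ and $\Delta(d\nu,\cdot)\leq0$ on $\cP_*^2$.
\end{lemma}
\begin{proof}
For small $d$ the CSP is a forest up to $o(n)$ constraints, and a forest has $Z=q^n$. The function $d\mapsto F(d\nu)$ is Lipschitz. By \eqref{eq_bal} and Jensen's inequality a new random constraint does not increase $\E\ln Z$, so the function is non-increasing. The second assertion now follows from \eqref{eq_m1}. Finally, let $\pi_\bullet$ be uniform on the vertices of $\cP(\Omega)$. On $\T_1$ we have $z\geq\frac1q\prod_a\psi_a(s,\ldots)$ for each $s$. Therefore $\Delta(d\nu,\pi_\bullet)\geq d\nu[\E\Lambda(\psi(\sigma))]-\ln q$.
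\end{proof}

\begin{lemma}\label{Lem_delta}
Let $\pi\in\cC$, let $\cD$ be the derivative of $\cT$ at $\pi$, and put $\xi_\ell=\cD^\ell(\pi_\bullet-\pi)$. Then $\xi_\ell\succeq0$ and $\chi_\ell(\pi)\leq C_\pi R(\xi_\ell)$ for all $\ell\geq0$.
\end{lemma}
\begin{proof}
The measure $\cT^\ell\pi$ is the law of $f$ on $\T_\ell$ reweighted by $z$. Hence, in the notation of \eqref{eq_mix},
$$\int g\,\mathrm d\xi_\ell=\E\sum_{v\in L}z(\eta)\Big(\sum_sa_s\,g(f(\eta^{v\to s}))-g(f(\eta))\Big).$$
This is non-negative for convex $g$. For $g=|\cdot-u|^2$ the bracket is at least $e^{-2\gamma}\min_s\eta^v(s)^2\,\osc_v^2$. The claim follows because $\osc_v$ does not depend on $\eta^v$ and $\pi=\cT\pi$ is carried by the interior of the simplex.
\end{proof}

If $\delta\succeq0$, then $|\int g\,\mathrm d\delta|\leq C_gR(\delta)$ for every smooth $g$, since $C_g|\cdot-u|^2\pm g$ is convex. In particular, $R(\delta)=0$ forces $\delta=0$.

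\section{Proof strategy}
In this section we derive Theorem~\ref{Thm_crit} from four propositions, which are proved in Sections~\ref{Sec_opt} and~\ref{Sec_contr}. Throughout these three sections $\nu$ satisfies the hypotheses of that theorem. The idea is that near $\dc$ each level of a minimising trial resembles either $\delta_u$ or an element of $\cC$. Two contraction estimates then show that the levels of either kind collapse exactly.

\subsection{Optimal trials}
A \emph{perturbation} is a model $\nu'$ that satisfies \SYM\ and \CVX\ and whose weight functions take values in $[1/2,3/2]$. Its size is $\|\nu'\|=\nu'[\exp(k^2)]$. Let $\nu_{\mathrm{AF}}$ be the unit mass at $1-\frac12(\one\{s=t\}-1/q)$. A perturbation is \emph{strict} if it is the sum of a perturbation and a positive multiple of $\nu_{\mathrm{AF}}$.

A trial of depth $r$ is \emph{optimal} if it attains $F_r$ and no trial of smaller depth has the same value. Each of the numbers $F_r$ is the value of an optimal trial of depth at most $r$.

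\begin{proposition}\label{Prop_opt}
Let $\tilde\nu=d\nu+\nu'$ with $\nu'$ strict. Every optimal trial for $\tilde\nu$ is proper, solves the cavity equation, and satisfies, on $\T_1$,
\begin{equation}\label{eq_zero}
\E\Lambda(W_l)=\tilde\nu[(k-1)\E\Lambda(W_l^\psi)]\qquad(0\leq l\leq r).
\end{equation}
\end{proposition}

We consider sequences of models $d_N\nu+\nu'_N$ with $d_N\to\dc$ and $\|\nu_N'\|\to0$, each equipped with a trial. The depths may be unbounded. We suppress the index $N$ and let $o(1)$ refer to $N\to\infty$. Such a sequence is \emph{critical} if $\sum_lp_lR_l\to0$. Since $R_l$ increases with $l$, this implies $R_0\to0$.

\begin{proposition}\label{Prop_lim}
If the $\nu_N'$ are strict and the trials are optimal, then the sequence is critical. For any choice of levels $l=l(N)$, every limit point of $\pi_l$ lies in $\cC\cup\{\delta_u\}$.
\end{proposition}

\subsection{Collapsing the hierarchy}
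It is convenient to add a level $-1$, with $\cF_{-1}$ generated by the tree alone and $\eta_{-1}=\E X_r$.

\begin{proposition}\label{Prop_top}
Along a critical sequence let $-1\leq i(N)\leq r$, and suppose that $\pi_i$ and $\pi_r$ both converge to $\pi$. Then on $\T_\ell$, for each fixed $\ell\geq1$,
$$\E\big[W_r|f(\eta_r)-f(\eta_i)|^2\big]\leq(C\chi_\ell(\pi)+o(1))\,\E|\eta_r-\eta_i|^2.$$
On the left $\eta_l$ stands for $(\eta_l^v)_{v\in L}$; on the right it refers to a single chain.
\end{proposition}

\begin{proposition}\label{Prop_bottom}
Consider a critical sequence of solutions of the cavity equation with $r\geq1$, $\pi_{r-1}\to\delta_u$ and $\pi_r\to\pi\in\cC$. Then for large $N$, $X_{r-1}$ is almost surely a function of $X_0$.
\end{proposition}

\begin{lemma}\label{Lem_one}
There are $\eps,c>0$ such that the following holds whenever $\nu'$ is strict and $|d-\dc|+\|\nu'\|<\eps$. Every optimal trial for $d\nu+\nu'$ is either trivial, or has depth one and satisfies $R_1\geq c$.
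\end{lemma}
\begin{proof}
We first show that $R$ is bounded away from zero on $\cC$. Suppose that $\pi^{(N)}\in\cC$ tends to $\delta_u$. The trials $(1,\delta_{\pi^{(N)}})$ for $\dc\nu$ form a critical sequence with $W_1=z$ and $\eta_0=u$. Proposition~\ref{Prop_top} with $i=0$ gives $R(\pi^{(N)})\leq(C\chi_\ell(\delta_u)+o(1))R(\pi^{(N)})$. For large $\ell$ this contradicts \eqref{eq_KS}. So we can fix $c>0$ with $R>2c$ on $\cC$.

If the lemma fails for this $c$, there is a sequence of non-trivial optimal trials that violate its conclusion. By Proposition~\ref{Prop_lim} we may assume that $\pi_r\to\pi'\in\cC\cup\{\delta_u\}$.

\emph{Case 1: $\pi'=\delta_u$.} Let $e=\eta_{-1}-u$. On $\T_1$ we have $\E|f-u|^2=O(R_r)$, and $W_r\to1$ in $L^2$ by Lemma~\ref{Lem_Theta} below. The cavity equation and Taylor's formula give
$$e=\E[W_r(f-u)]=\E[f-u]+o(\sqrt{R_r})=\bar\Phi e+o(\sqrt{R_r}),\qquad\bar\Phi=(d_N\nu+\nu_N')[k(k-1)\Phi_\psi].$$
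By \eqref{eq_bal} the matrix $\bar\Phi$ is negative semidefinite on $\one^\perp$. Hence $|e|^2=o(R_r)$. Now Proposition~\ref{Prop_top} with $i=-1$ yields, on $\T_\ell$,
$$R_r=\E[W_r|f(\eta_r)-u|^2]\leq(2C\chi_\ell(\delta_u)+o(1))R_r+C_\ell|e|^2.$$
By \eqref{eq_KS} we get $R_r=0$ for large $N$. The trial then has value $\ln q$ and, being optimal, is trivial. This is a contradiction.

\emph{Case 2: $\pi'\in\cC$.} Let $j$ be the least level with $R_j>c$. For large $N$ it exists and $j\geq1$. Along a subsequence, Proposition~\ref{Prop_lim} gives $\pi_{j-1}\to\delta_u$ and $\pi_j\to\pi\in\cC$. Since $(\eta_l)$ is a martingale we have $\pi\preceq\pi'$, and hence $\pi=\pi'$. The variable $f(\eta_j)$ is $\cF_j$-measurable, and conditional expectations minimise the mean square error. So the cavity equation and Proposition~\ref{Prop_top} imply
$$\E|\eta_r-\eta_j|^2\leq\E[W_r|f(\eta_r)-f(\eta_j)|^2]\leq(C\chi_\ell(\pi)+o(1))\E|\eta_r-\eta_j|^2.$$
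As $\pi$ is stable, $\eta_r=\eta_j$ almost surely for large $N$. The levels above $j$ can then be removed without changing the value, so $j=r$ by optimality. Proposition~\ref{Prop_bottom} shows that the levels $1,\ldots,r-1$ can be removed as well. Thus $r=1$ and $R_1>c$, which is again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_crit}}
Fix $d\in(\dc,\dc+\eps)$ with $\eps$ small, and write $D=\ln q-F(d\nu)>0$ and $x=d-\dc$. Let
$$\nu_N'=b_N\Big(\nu_{\mathrm{AF}}+\sum_{K\leq N\text{ even}}\nu_{K,1/N}\Big),$$
where $b_N>0$ is so small that $\|\nu_N'\|\to0$. For large $N$, Lemma~\ref{Lem_one} and Proposition~\ref{Prop_MP} show that $d\nu+\nu_N'$ has $F=F_1<F_0=\ln q$. They also provide an optimal trial $(m^{(N)},\mu^{(N)})$ of depth one with $R_1\geq c$. Lemma~\ref{Lem_small} below gives $1-m^{(N)}\leq C\sqrt D+o(1)$.

Let $(m_d,\mu_d)$ be a subsequential limit of these trials. By continuity it solves the cavity equation and satisfies (i), $R_1\geq c$ and $1-m_d\leq C\sqrt D$. We have $m_d<1$ because $\cB_{d\nu}(1,\mu_d)\geq F_0(d\nu)=\ln q$. As $m_d$ is an interior minimiser, this inequality and Taylor's formula give $D\leq C(1-m_d)^2$. Hence $1-m_d\asymp\sqrt D$.

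Next, Lemma~\ref{Lem_small} shows that $R_0\to0$ as $x\to0$, and that $|\nu[\cE_\psi(\mu_d)]|\leq C\sqrt D$. By \eqref{eq_dB},
$$\ln q=F(\dc\nu)\leq\cB_{\dc\nu}(m_d,\mu_d)\leq\ln q-D+Cx\sqrt D+Cx^2,$$
so $D\leq Cx^2$. Conversely, there are optimal trials with $R_1\geq c$ for models arbitrarily close to $\dc\nu$. So Proposition~\ref{Prop_lim} supplies some $\pi\in\cC$. By \eqref{eq_dDelta} we have $\Delta(d\nu,\pi)\geq cx$. Taking $1-m$ to be a small multiple of $x$ in \eqref{eq_m1} gives $D\geq cx^2$. This proves (ii).

For (iii), fix $N$ and an even $K\leq N$, and replace the amplitude $1/N$ of the $K$th summand by $t/N$. The functions $t\mapsto\frac1n\E\ln Z$ are semiconvex uniformly in $n$. Their limit is at most the smooth function $t\mapsto\cB(m^{(N)},\mu^{(N)})$, with equality at $t=1$. Hence their derivatives at $t=1$ converge to that of $\cB$.

By the Mecke formula and \eqref{eq_dB}, both derivatives have the form $b_N\E[1-1/\bck\psi]$, with $\psi$ drawn from $\nu_{K,1/N}$. Here $\bck\cdot$ is the Boltzmann average at $K$ random variables and the cascade average, respectively. Now
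$$\E[1/\bck\psi-1]=N^{-2}\,\E\Big\langle\prod_{i=1}^Kh_i\Big\rangle^2+O(N^{-4}),\qquad\E[h_1(s)h_1(t)]=\frac{\one\{s=t\}-1/q}{4q}.$$
Consequently,
\begin{equation}\label{eq_mom}
\limsup_{n\to\infty}\Big|\E\bck{\rho(\sigma_1,\sigma_2)^K}-m^{(N)}\big(R_0^{(N)}\big)^K-\big(1-m^{(N)}\big)\big(R_1^{(N)}\big)^K\Big|\leq C(4q)^KN^{-2}.
\end{equation}

The vectors $(\sigma_x-u)_{x\leq n}$ lie on a sphere and have inner products $n\rho$. We may therefore add the Gaussian perturbation of~\cite[Section~3.2]{book}, which for suitable parameters enforces the Ghirlanda--Guerra identities in the limit. It changes $\E\ln Z$ by $o(n)$, uniformly in its parameters and in the model. So \eqref{eq_mom} remains true uniformly in those parameters.

Let $N=N(n)\to\infty$ slowly along our subsequence, and then choose the parameters. The law of $|\rho(\sigma_1,\sigma_2)|$ converges to $m_d\delta_{R_0}+(1-m_d)\delta_{R_1}$. Under the Ghirlanda--Guerra identities overlaps are non-negative, and the overlap array has the law of the cascade with the same overlap distribution~\cite[Chapter~2]{book}. This proves (iii).\qed

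\section{Optimal trials near the threshold}\label{Sec_opt}

\subsection{Proof of Proposition~\ref{Prop_opt}}
If $m_1=0$ or two of the $m_l$ coincide, then two levels can be merged. If $m_r=1$, then $X_{r-1}$ can be replaced by its mean, because $z$ and $\psi$ are affine in each input. So an optimal trial is proper, and $\cB$ is stationary in each $m_l$. Differentiating the recursion gives
$$\frac{\partial}{\partial m_l}\E\ln z_0=m_l^{-2}\,\E[W_l\ln(W_l/W_{l-1})]=m_l^{-2}\big(\E\Lambda(W_l)-\E\Lambda(W_{l-1})\big),$$
and similarly for $\psi$. Summing over the levels proves \eqref{eq_zero}.

Let $\delta=\hat\mu-\mu$ and $\mu_t=\mu+t\delta$. Minimality and \eqref{eq_dB} show that at $t=0$,
$$0\leq\frac{\mathrm d}{\mathrm dt}\cB_{\tilde\nu}(\vm,\mu_t)=\tilde\nu[k(k-1)\cE_\psi(\delta,\delta,\mu,\ldots,\mu)]=\frac{\mathrm d^2}{\mathrm dt^2}\tilde\nu[\cE_\psi(\mu_t)].$$
Since $\nu'$ is strict, there is $b>0$ such that $\phi_j(\rho)-b2^{-j}|\rho|^2$ is convex for all $j$. By \eqref{eq_series} the last expression is therefore negative unless $\rho^{\hat\mu}_{\boldsymbol\alpha}=\rho^\mu_{\boldsymbol\alpha}$ for all $\boldsymbol\alpha$. These moments determine the law of the array $(\eta_\alpha)$. The array determines $X_0$ by the law of large numbers. Thus $\hat\mu=\mu$.\qed

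\subsection{Proof of Proposition~\ref{Prop_lim}}
Let $Q(\pi)=\nu[\E(\psi(\eta^1,\ldots,\eta^k)-1)^2]$, with independent inputs from $\pi$. If $Q(\pi)=0$, then $\psi(\eta,\ldots,\eta)=1$ for all $\eta$ in the support of $\pi$. So by \SEP\ the continuous function $Q$ vanishes only at $\delta_u$. By compactness, for each $\eps>0$ there is $C_\eps$ such that $R\leq\eps+C_\eps Q$.

\begin{lemma}\label{Lem_small}
Let $\tilde\nu=d\nu+\nu'$ with $|d-\dc|+\|\nu'\|$ small, and let $D=\ln q-F(\tilde\nu)$. Every proper solution of the cavity equation with value at most $\ln q$ satisfies
$$\sum_lp_lQ(\pi_l)+|\tilde\nu[\cE_\psi(\mu)]|\leq C\sqrt D.$$
\end{lemma}
\begin{proof}
Replace each $\psi$ by $1+t(\psi-1)$, for $t$ near $1$. This preserves \SYM\ and \CVX. Let $F(t)$ be the free energy and $\cB(t)$ the value of the trial. By \eqref{eq_dB} we have $\cB'(1)=-A$, where
$$A=\tilde\nu\big[\E(1/\bck\psi-1)\big]=\tilde\nu\big[\E(1-\bck\psi)\big]+\tilde\nu\big[\E(\bck\psi-1)^2/\bck\psi\big].$$
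The first summand is non-negative by \eqref{eq_bal}. The second is at least $c\,\nu[\E(\bck\psi-1)^2]=c\sum_lp_lQ(\pi_l)$. The inequalities $1-y\leq-\ln y\leq1/y-1$ also give $0\leq-\tilde\nu[\cE_\psi(\mu)]\leq A$. So it remains to bound $A$.

The logarithm of each weight has a bounded second derivative in $t$. Hence $F(t)+Ct^2$ is convex. As $F(1-h)\leq\ln q$, we obtain for small $h>0$ that
$$\ln q-2D-Ch^2\leq F(1+h)\leq\cB(1+h)\leq\ln q-hA+Ch^2.$$
Taking $h=\sqrt D$, or $h\downarrow0$ if $D=0$, gives $A\leq C\sqrt D$.
\end{proof}

Along our sequences the trees $\T_\ell$ converge in total variation to $\T_\ell(\dc\nu)$. Their offspring generating functions are uniformly bounded on compact sets, so $\E\exp(C|\T_\ell|)$ stays bounded for all $C$ and $\ell$. All integrands below are at most $\exp(C|\T_\ell|)$. \emph{It therefore suffices to take limits on each fixed tree.}

Put $\Theta=\sum_lp_l|\ln z_l|$. Changing the chain at one leaf changes each $\ln z_l$ by at most $\gamma$, and hence $\Theta$ by at most $\gamma$. Also $\Theta\leq\gamma|L|$. These bounds do not involve the depth.

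\begin{lemma}\label{Lem_Theta}
Along a critical sequence, for each fixed $\ell$, we have $\E\Theta\to0$ and $\E(W_r-z)^2\to0$. The same holds with a fixed $\psi$ in place of $z$.
\end{lemma}
\begin{proof}
Fix the tree, allow constants to depend on it, and let $0<\eps<1/2$. Let $j$ be the largest level with $m_j\leq1-\eps$. Then $\sum_{l>j}p_l<\eps\leq\sum_{l\geq j}p_l$, and so $R_j\leq\eps^{-1}\sum_lp_lR_l\to0$. Monotonicity of power means gives
$$(\E_jz^{1-\eps})^{1/(1-\eps)}\leq z_j\leq\E_jz=z(\eta_j).$$
Hence $\E|\ln z_j|\leq C\eps+o(1)$. For $l\leq j$ we have $\E_l\ln z_j\leq\ln z_l\leq\E_l[z_j-1]$, and thus $\E|\ln z_l|\leq C\eps+o(1)$ uniformly in $l$. The levels above $j$ contribute at most $C\eps$ to $\Theta$. This shows that $\E\Theta\to0$. The second claim follows from \eqref{eq_W}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_lim}]
We have $F(d_N\nu+\nu_N')\to F(\dc\nu)=\ln q$. So the sequence is critical by Proposition~\ref{Prop_opt} and Lemma~\ref{Lem_small}. Suppose that $\pi_l\to\pi$. Since $R_0\to0$ we have $\pi\in\cP_*^2$.

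On $\T_1$ let $\hat\eta_l=\E_l[W_rf]/W_l$. By the cavity equation, $\hat\eta_l$ has law $\pi_l$ after reweighting by $W_l$. As $z$ and $zf$ are affine in each input, Lemma~\ref{Lem_Theta} gives
$$\E|W_l-z(\eta_l)|\to0,\qquad\E|W_l\hat\eta_l-z(\eta_l)f(\eta_l)|\to0,\qquad\E|W_l^\psi-\psi(\eta_l)|\to0.$$
The first two limits show that $\cT\pi=\pi$. The first and the third turn \eqref{eq_zero} into $\Delta(\dc\nu,\pi)=0$.
\end{proof}

\section{The contraction estimates}\label{Sec_contr}
Both estimates bound a variance under a reweighted measure by a sum of single leaf contributions. Order the leaves and write $v-1$ for the predecessor of $v$. Let $\Theta^v$ be $\Theta$ recomputed with the entire chain at $v$ replaced by an independent copy, and put
$$K_v=e^{\gamma+1}+|L|e^{2\gamma|L|}\one\{\Theta^v>1\}.$$
Given the tree, $K_v$ is independent of the chain at $v$. Along a critical sequence $K_v\to e^{\gamma+1}$ in probability.

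\begin{lemma}\label{Lem_var}
Let $-1\leq i\leq j\leq r$ with $j\in\{r-1,r\}$ and $j\geq0$. Put $S^v=X_j^v$ and $\bar S^v=\E_iS^v$. Suppose that $y>0$ and $yG$ are affine in each of $|L|$ arguments, that changing one argument changes $\ln y$ by at most $\gamma$, and that $W_j\leq y(S)e^\Theta$. Let $S^{[v]}$ agree with $S$ on the leaves up to and including $v$, and with $\bar S$ on the rest. Then
$$\E_i\big[W_j|G(S)-G(\bar S)|^2\big]\leq\sum_v\E_i[K_vD_v],\qquad D_v=y(S^{[v]})\,|G(S^{[v]})-G(S^{[v-1]})|^2.$$
\end{lemma}
\begin{proof}
Given $\cF_i$, the sequence $G(S^{[v]})$ is a martingale under the measure reweighted by $y(S)$. Hence $\E_i[y(S)|G(S)-G(\bar S)|^2]=\sum_v\E_iD_v$. This handles the event $\Theta\leq\gamma+1$. Off this event we have $\Theta^v>1$ for every $v$. There we apply the Cauchy--Schwarz inequality to the telescoping sum and use $W_j\leq e^{2\gamma|L|}y(S^{[v]})$.
\end{proof}

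\subsection{Proof of Proposition~\ref{Prop_top}}
By \eqref{eq_W} we may apply Lemma~\ref{Lem_var} with $j=r$, $y=z$ and $G=f$. By \eqref{eq_mix},
$$D_v\leq Cz(\eta^{v\to u})\,\osc_v^2\,|\eta_r^v-\eta_i^v|^2,\qquad\text{where }\eta=S^{[v]}.$$
Given the tree, the last factor is independent of the other factors and of $K_v$. The laws of all the inputs converge to $\pi$, which has mean $u$. Therefore $\E\sum_vK_vz(\eta^{v\to u})\osc_v^2\to e^{\gamma+1}\chi_\ell(\pi)$.\qed

\subsection{Proof of Proposition~\ref{Prop_bottom}}
Since $p_rR_r\to0$ and $\pi\neq\delta_u$, we have $m=m_r\to1$. Consider the \emph{surveys} $S^v=X^v_{r-1}$ and $\bar S^v=\E_0S^v$, which are probability measures on $\cP(\Omega)$. Let $g$ range over the $1$-Lipschitz functions on $\cP(\Omega)$ with $g(u)=0$, and write $S(g)=\int g\,\mathrm dS$. Put
$$V^v=\sup_g\E_0\big(S^v(g)-\bar S^v(g)\big)^2,\qquad V=\E V^v.$$
We have to show that $V=0$ for large $N$. With $\mathrm dS$ denoting the product of the surveys, define
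$$y(S)=\int z^m\,\mathrm dS,\qquad G(S)=\frac1{y(S)}\int z^mg(f)\,\mathrm dS.$$
Then $Y_{r-1}(g)=G(S)$, and $W_{r-1}\leq y(S)e^\Theta$ by \eqref{eq_W}. As $G(\bar S)$ is $\cF_0$-measurable, the cavity equation and Lemma~\ref{Lem_var} give
\begin{equation}\label{eq_V}
V\leq\E\sup_g\E_0\big[W_{r-1}(G(S)-G(\bar S))^2\big]\leq\E\sup_g\sum_v\E_0[K_vD_v].
\end{equation}

\emph{The effect of one leaf.} Fix $v$ and freeze the other arguments at their values in $S^{[v]}$. Let $y_v(\eta^v)$ and $G_v(\eta^v)$ be the values of $y$ and $G$ when the survey at $v$ is the point mass at $\eta^v$. The function $h=y_v\cdot(G_v-G(S^{[v-1]}))$ satisfies $\bar S^v(h)=0$, and
$$D_v=\frac{(S^v(h)-\bar S^v(h))^2}{y(S^{[v]})},\qquad\Lip(h)\leq Cy_v(u)\Lip(G_v).$$
For the last bound note that $G(S^{[v-1]})$ is an average of values of $G_v$.

For $s\in\Omega$ let $\E^s$ average over the inputs at the other leaves, drawn from their surveys and reweighted by $z(\eta^{v\to s})$. Define
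$$\lambda_v=\max_s\E^s\osc_v+\max_{s,t}\sup_g\big|(\E^s-\E^t)\,g(f(\eta^{v\to u}))\big|.$$
If $m=1$, then $G_v(\eta^v)$ is a convex combination of the numbers $\E^sg(f(\eta))$, with coefficients that are $C$-Lipschitz in $\eta^v$. So $\Lip(G_v)\leq C\lambda_v$ by \eqref{eq_mix}. For general $m$ we incur an error of at most $e^{C|\T_\ell|}(1-m)$, uniformly in $g$. Given the tree, $K_v$, $y_v(u)$ and $\lambda_v$ are independent of the chain at $v$. Thus \eqref{eq_V} yields
\begin{equation}\label{eq_V2}
V\leq\Big(C\,\E\sum_vy_v(u)\lambda_v^2+o(1)\Big)V.
\end{equation}

\emph{The limit.} The quantity $\lambda_v$ is continuous in the surveys, since its second term is a Wasserstein distance. Passing to a subsequence, we may assume that the laws of $S^v$ and $\bar S^v$ converge. A survey drawn from either limit law has expectation $\pi$, and almost surely has barycentre $u$. For such surveys $\int z(\eta^{v\to s})\,\mathrm dS=1$. It remains to bound $\E\sum_v\lambda_v^2$ on $\T_\ell(\dc\nu)$ for independent surveys of this kind.

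For any variable $w$ define $\osc_w$ by deleting the descendants of $w$ and treating $w$ as a leaf. Let $o_w^2=\E[z\,\osc_w^2\mid\T_\ell]$, with inputs from $\pi$. This does not depend on the subtree below $w$. Since $\cT\pi=\pi$, the sum of $o_w^2$ over generation $j$ has mean $\chi_j(\pi)$.

Let $v_0,\ldots,v_\ell=v$ be the variables on the path from the root to $v$. Let $f^{(j)}$ be the root marginal when $v_j$ is made a leaf with input $u$. Then $f^{(0)}=u$ and
$$g(f(\eta^{v\to u}))=\sum_{j<\ell}A_j,\qquad A_j=g(f^{(j+1)})-g(f^{(j)}),\qquad|A_j|\leq\osc_{v_j}.$$
The term $A_j$ does not involve the inputs below $v_{j+1}$. Integrating out those inputs in $\E^sA_j$ leaves $v_{j+1}$ as a leaf with input $M_{v_{j+1},v}\,s$. The partition function is linear in this input. Hence, by the Cauchy--Schwarz inequality,
$$|(\E^s-\E^t)A_j|\leq C\|M_{v_{j+1},v}\|\Big(\int z(\eta^{v\to u})\,\osc_{v_j}^2\,\mathrm dS\Big)^{1/2}.$$
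The term $\E^s\osc_v$ is bounded in the same way. Averaging over the surveys, we obtain
$$\E[\lambda_v^2\mid\T_\ell]^{1/2}\leq Co_v+C\sum_{j<\ell}o_{v_j}\|M_{v_{j+1},v}\|.$$
Minkowski's inequality, the branching property and \eqref{eq_KS} now give
$$\Big(\E\sum_v\lambda_v^2\Big)^{1/2}\leq C\chi_\ell(\pi)^{1/2}+C\sum_{j<\ell}\chi_j(\pi)^{1/2}(\dc/\dKS)^{(\ell-j-1)/2}.$$
This tends to zero as $\ell\to\infty$, because $\pi$ is stable and $\dc<\dKS$. For a large fixed $\ell$ and large $N$, \eqref{eq_V2} therefore reads $V\leq V/2$.\qed

\section{Generic models}
In this section we prove Theorem~\ref{Thm_main}. Abbreviate $J_K=J_{\nu_K}$, and let $c_j=1/(2j(2j-1))$. Then $\frac12(\Lambda(1+x)+\Lambda(1-x))=\sum_{j\geq1}c_jx^{2j}$ and $\sum_jc_j=\ln2$. The first lemma explains the choice of $\nu_2$ and $\nu_4$.

\begin{lemma}\label{Lem_ratio}
If $\pi\in\cP_*^2\setminus\{\delta_u\}$ and $\delta\succeq0$, then the derivative of $\ln(J_4/J_2)$ at $\pi$ in the direction $\delta$ is at least $R(\delta)/(2R(\pi))$.
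\end{lemma}
\begin{proof}
Let $t_j(\pi)=\int\E\,h_1(\eta)^{2j}\,\mathrm d\pi(\eta)$, with $h_1$ extended linearly. Then $J_K=\sum_jc_jt_j^K$ and $t_1=R/(4q)$. Since $|h_1|\leq1/2$, we have $t_j(\pi)\leq4^{1-j}t_1(\pi)$. Comparing second derivatives gives $0\leq t_j(\delta)\leq j(2j-1)4^{1-j}t_1(\delta)$. Writing $t=t_1(\pi)$, we find
$$DJ_2[\delta]\leq\tfrac{16}{15}\,t\,t_1(\delta),\qquad J_2\geq t^2/2,\qquad DJ_4[\delta]\geq2t^3\,t_1(\delta),\qquad J_4\leq t^4\ln2.$$
The claim follows because $2/\ln2-32/15>1/2$.
\end{proof}

For a model $\tilde\nu$ and $\pi\in\cP_*^2$ put $B(\delta,\delta')=\tilde\nu[k(k-1)\cJ_\psi(\delta,\delta',\pi,\ldots,\pi)]$.

\begin{lemma}\label{Lem_form}
If $\delta,\delta'\succeq0$, then $0\leq B(\delta,\delta')\leq C_\delta R(\delta')$.
\end{lemma}
\begin{proof}
Fix all but two arguments of $\psi$. The function $y\mapsto\int\Lambda(\psi(x,y))\,\mathrm d\delta(x)$ is smooth, which gives the upper bound. Its second derivative in a direction $e$ is $\int\psi(x,e)^2/\psi(x,y)\,\mathrm d\delta(x)$. This is non-negative because the integrand is convex in $x$. So the function is convex, which gives the lower bound.
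\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
Every $\nu^b$ satisfies \SYM, \CVX\ and \SEP. By Theorem~\ref{Thm_crit} it suffices to show that for almost every $b$ the elements of $\cC=\cC(b)$ are incomparable and stable. Identify $x\in\RR^3$ with $x_0\nu+x_1\nu_2+x_2\nu_4$, and put $x(b)=\dc(\nu^b)(1,b_1,b_2)$. Lemma~\ref{Lem_dc} gives
\begin{equation}\label{eq_neg}
\Delta(x(b),\pi)\leq0\qquad\text{for all $b$ and all }\pi\in\cP_*^2.
\end{equation}

\emph{Regularity of the threshold.} Fix a compact box $U\subset(0,\infty)^2$; the threshold is bounded on $U$. For $M\in\mathbb N$ let $U_M$ be the set of $b\in U$ for which there is a vector $p$ with $|p|\leq M$ and
$$\dc(\nu^{b'})\leq\dc(\nu^b)+p\cdot(b'-b)+M|b'-b|^2\qquad\text{for all }b'\in U.$$
If $\pi\in\cC(b)$, then $\partial_d\Delta(d\nu^b,\pi)>0$ at $d=\dc$ by \eqref{eq_dDelta}. The implicit function theorem and Lemma~\ref{Lem_dc} then give a smooth upper bound on the threshold near $b$ that is exact at $b$. So every $b\in U$ with $\cC(b)\neq\emptyset$ lies in some $U_M$.

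The infimum of the above paraboloids over $b\in U_M$ is semiconcave and agrees with the threshold on $U_M$. We apply Alexandrov's theorem and the Lebesgue density theorem. They show that almost every $b\in U_M$ is a density point of $U_M$ at which, for some linear map $A:\RR^2\to\RR^3$,
\begin{equation}\label{eq_Alex}
x(b+h)=x(b)+Ah+O(|h|^2)\qquad(b+h\in U_M).
\end{equation}
Fix such a $b$. Choose a unit vector $e$ for which the coordinate $(Ae)_0$ vanishes. Then $\dot\nu=Ae=\dc(\nu^b)(e_1\nu_2+e_2\nu_4)$.

\emph{Incomparability.} Let $\pi\in\cC(b)$. By \eqref{eq_neg} the function $h\mapsto\Delta(x(b+h),\pi)$ is maximal at $h=0$. Since $b$ is a density point, its linear term vanishes. Hence
\begin{equation}\label{eq_flat}
J_{\dot\nu}(\pi)=0,\qquad\Delta(x(b+h),\pi)\geq-C|h|^2\quad(b+h\in U_M).
\end{equation}
Thus $e_2\neq0$, and $J_4/J_2$ has the constant value $-e_1/e_2$ on $\cC(b)$. Integrating Lemma~\ref{Lem_ratio} along a segment shows that distinct elements of $\cC(b)$ are incomparable.

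\emph{Stability.} Fix $\pi\in\cC(b)$ and $j\geq1$. In the notation of Lemma~\ref{Lem_delta} let
$$\pi^{(s)}=\frac1j\sum_{\ell<j}\cT^\ell(\pi+js\,\xi_0)=\pi+s\delta+O(s^2),\qquad\delta=\sum_{\ell<j}\xi_\ell.$$
For small $s>0$ we have $\pi^{(s)}\in\cP_*^2$. Given $\tau\in\RR$, choose $h=s\tau e+o(s)$ with $b+h\in U_M$.

We expand $\Delta$ at $(x(b),\pi)$ by differentiating \eqref{eq_dDelta}. The first derivative in $\pi$ vanishes. The mixed second derivative in the directions $\dot\nu,\delta$ is $DJ_{\dot\nu}[\cD\delta]$. The second derivative in the direction $\delta$ is $B(\cD\delta-\delta,\delta)$. So \eqref{eq_neg}, \eqref{eq_Alex} and \eqref{eq_flat} yield
$$0\geq\Delta(x(b+h),\pi^{(s)})\geq s^2\Big(-C\tau^2+\tau DJ_{\dot\nu}[\cD\delta]-\tfrac12B(\delta-\cD\delta,\delta)\Big)+o(s^2),$$
with $C$ independent of $j$ and $\tau$. Let $s\to0$ and optimise over $\tau$. Since $\delta-\cD\delta=\xi_0-\xi_j$, Lemma~\ref{Lem_form} gives
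$$DJ_{\dot\nu}[\cD\delta]^2\leq2C\,B(\xi_0-\xi_j,\delta)\leq2C\,B(\xi_0,\delta)\leq C'R(\delta).$$
On the other hand, $J_{\dot\nu}(\pi)=0$ implies $DJ_{\dot\nu}=\dc e_2J_4\,D\ln(J_4/J_2)$ at $\pi$. So $|DJ_{\dot\nu}[\cD\delta]|\geq cR(\cD\delta)$ by Lemma~\ref{Lem_ratio}. Altogether,
$$\Big(\sum_{\ell=1}^jR(\xi_\ell)\Big)^2\leq C''\sum_{\ell=0}^{j-1}R(\xi_\ell)\qquad\text{for all }j.$$
Hence $\sum_\ell R(\xi_\ell)<\infty$, and $\pi$ is stable by Lemma~\ref{Lem_delta}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{Lem_spin}}\label{Apx}
We use two functionals from coding theory, the capacity and the Bhattacharyya parameter~\cite{RU}. Let $d=\dc$ and $\lambda=\tanh\beta$, and identify $\eta$ with $\theta=\eta(1)-\eta(-1)$. Expand $1-\sqrt{1-x}=\sum_{j\geq1}b_jx^j$. The ratios $b_j/c_j=2j\binom{2j}j4^{-j}=1,\frac32,\ldots$ are increasing. For $\pi\in\cP_*^2$ put
$$t_j=\int\theta^{2j}\,\mathrm d\pi,\qquad\hat t_j=d\lambda^{2j}t_j^{k-1},\qquad y=\sum_jc_j\hat t_j,\qquad I(\pi)=\sum_jc_jt_j,\qquad P(\pi)=\sum_jb_jt_j.$$
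On $\T_1$ we have $z(1+s\theta)=\prod_a(1+sx_a)$ for $s=\pm1$, where $\theta$ refers to the root and $x_a$ is as in Theorem~\ref{Thm_spin}. Therefore
\begin{equation}\label{eq_A1}
\E\Lambda(z)=y-I(\cT\pi),\qquad1-P(\cT\pi)=\E\prod_a\sqrt{1-x_a^2}=\exp\Big(-\sum_jb_j\hat t_j\Big)\leq e^{-y}.
\end{equation}

Now let $\pi\in\cC$ and $I=I(\pi)>0$. The equation $\Delta=0$ reads $y-I=\frac{k-1}k\sum_jc_j\hat t_jt_j$. Both $\hat t_j$ and $t_j$ decrease in $j$. By Chebyshev's sum inequality the sum is at least $yI/\ln2$, and so
\begin{equation}\label{eq_A2}
\frac1I-\frac1y\geq\frac{k-1}{k\ln2}>1.2.
\end{equation}
For $s\in[0,y]$ let $\pi^s$ be the image of $\pi$ under $\cT$ at degree $ds/y$. Put $I(s)=I(\pi^s)$ and $t(s)=t_1(\pi^s)$, so that $I(0)=0$ and $I(y)=I$. By \eqref{eq_A1} and the insertion formula preceding \eqref{eq_dDelta},
\begin{equation}\label{eq_A3}
I'(s)=1-\frac1y\sum_jc_j\hat t_j\,t_j(\pi^s)\geq1-t(s),\qquad1-P(\pi^s)\leq e^{-s}.
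\end{equation}

\emph{Step 1: $y>1$.} Otherwise \eqref{eq_A2} gives $I(s)<5/11$ for all $s$. By Jensen's inequality $I(s)\geq\sum_jc_jt(s)^j$. Since $\sum_jc_j0.8^j>0.47$, we get $t(s)\leq0.8$. The inequality $\sum_jb_jx^j\leq1.2\sum_jc_jx^j$ holds at $x=0.8$, where the left side is below $0.553$. It then holds on $[0,0.8]$, because $1.2c_j-b_j<0$ for $j\geq2$. Thus $I'(s)\geq(1-1.2I(s))^2$. Integrating gives $I\geq y/(1+1.2y)$, contrary to \eqref{eq_A2}.

\emph{Step 2: $y>0.605k$.} The numbers $c_j-(2\ln2-1)b_j$, $j\geq2$, sum to zero and change sign once, from positive to negative. So their power series is non-negative on $[0,1]$. For $H(s)=\ln2-I(s)$, this and \eqref{eq_A3} give
$$H(s)\leq(1-\ln2)(1-t(s))+(2\ln2-1)(1-P(\pi^s))\leq-(1-\ln2)H'(s)+(2\ln2-1)e^{-s}.$$
Put $a=2-1/\ln2=0.5573\ldots$. Integrating and using $y>1$, we find
$$H(y)\leq ae^{-y}+(\ln2-a)e^{-y/(1-\ln2)}\leq0.83\ln(2)\,e^{-y}.$$
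The first inequality of \eqref{eq_A2} is equivalent to $yH(y)/I+y/k\geq\ln2$. Hence the convex decreasing function $g(y)=y/(e^y-1)$ satisfies
$$0.83\,g(y)+y/k\geq\ln2.$$
At $y=1$ the left side is below $0.65$. At $y=0.605k$ we have $g(y)<1/(2k-2)$. Indeed, this says that $e^{0.605k}>1+1.21k(k-1)$, which holds for $k=6$ (as $37.7>37.3$) and then by induction. So at this point the left side is below $0.688<\ln2$. By convexity we conclude that $y>0.605k$, and therefore
$$\vartheta=2(k-1)g(y)<1.$$

\emph{Step 3: contraction.} Let $\pi'\succeq\pi$ and $\delta\succeq0$. Then $y'=y(\pi')\geq y>1$ and $t_1(\pi')\geq t_1(\pi)\geq P(\pi)\geq1-e^{-y}$. By \eqref{eq_A1}, the derivative of $P\circ\cT$ at $\pi'$ in the direction $\delta$ is at most
$$e^{-y'}(k-1)\,d\lambda^2t_1(\pi')^{k-2}P(\delta)\leq\frac{2(k-1)y'e^{-y'}}{t_1(\pi')}P(\delta)\leq\vartheta P(\delta).$$
If $\pi'\in\cC$, then integrating along the segment from $\pi$ to $\pi'$ gives $P(\pi'-\pi)\leq\vartheta P(\pi'-\pi)$. Since $P(\delta)\geq t_1(\delta)/2=R(\delta)$, this forces $\pi'=\pi$. Taking $\pi'=\pi$ and $\delta=\xi_\ell$ gives $R(\xi_\ell)\leq P(\xi_\ell)\leq\vartheta^\ell$. So $\pi$ is stable by Lemma~\ref{Lem_delta}.\qed

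\end{document}
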